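\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{MT}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\Pp}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\title{The Geometric Rank of Outer Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the largest dimension in which Euclidean cubes of every size embed
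uniformly quasi-isometrically in the Outer space of $F_n$. For the symmetrized
Lipschitz metric it is $2n-2$, and all of $\R^{2n-2}$ embeds. For the
asymmetric Lipschitz metric it is $2n-3$. The upper bounds come from a
dimension theorem for asymptotic cones. These are counterparts for Outer space
of the rank theorems for mapping class groups and Teichm\"uller space.
\end{abstract}

\section{Introduction}

The large scale geometry of a symmetric space is organized by its flats, and
their dimension is its first quasi-isometry invariant. Brock-Farb \cite{BrF}
asked for the corresponding invariant for mapping class groups and
Teichm\"uller space. It was computed by Behrstock-Minsky \cite{BM} and
Hamenst\"adt \cite{Ham} for the mapping class group, in \cite{BM} for the
Weil-Petersson metric, and by Eskin-Masur-Rafi \cite{EMR} for the Teichm\"uller
metric.

Outer space $\X_n$ carries the Lipschitz metric $d$, which is not symmetric,
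and its symmetrization $\rho(x,y)=\max\{d(x,y),d(y,x)\}$. Algom-Kfir \cite{AK}
found negative curvature along the axes of fully irreducible automorphisms, and
Algom-Kfir and Bestvina \cite{AKB} showed that a single potential function
controls the asymmetry of $d$. The problem of understanding the quasi-flats and
asymptotic cones of Outer space was posed by Francaviglia-Martino
\cite[\S 9]{FM}. In this paper we compute the rank of both metrics. We are not
aware of any earlier finite upper bound in general rank.

The {\it geometric rank} of a possibly asymmetric metric space $(X,\delta)$ is
the supremum of those $k$ for which there is a constant $L$ such that, for every
$R$, some map $f:[0,R]^k\to X$ satisfies
$$L^{-1}|u-v|-L\leq \delta(f(u),f(v))\leq L|u-v|+L$$
for all ordered pairs $u,v$.

\begin{MT}
Let $n\geq 2$.
\begin{enumerate}[(i)]
\item The geometric rank of $(\X_n,\rho)$ is $2n-2$. Moreover, $\R^{2n-2}$
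embeds quasi-isometrically in $(\X_n,\rho)$.
\item The geometric rank of $(\X_n,d)$ is $2n-3$.
\end{enumerate}
\end{MT}

Thus asymmetry costs exactly one dimension. For comparison, $\X_n$ has
dimension $3n-4$ and $Out(F_n)$ has virtual cohomological dimension $2n-3$
\cite{CV}. The upper bounds hold in a stronger, topological form (Theorem
\ref{dimension}): for instance, no asymptotic cone of $\X_n$ contains a
topological cube of dimension $2n-1$. As applications we obtain obstructions to
quasi-isometric embeddings into and out of Outer space (Corollary
\ref{embeddings}), and we show that a quasi-flat of top dimension must go
linearly deep into the thin part (Corollary \ref{deep}).

The arguments of \cite{BM,EMR} rest on distance formulas. Ours uses none. We
cut a graph into layers at the large gaps between its {\it successive minima}.
Each layer has a size, and a shape which is a point in the spine of a relative
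Outer space. Sizes and shapes together range over a polyhedron of dimension at
most $2n-2$. The remaining information is the way each layer is attached to
those below it. We show that a chain of $m$ bounded steps changes this
information by only $O(\log m)$, so that it contributes no dimension to an
asymptotic cone.

Several tools are borrowed. Filtering a graph by scales is the idea behind the
bordification of Bestvina-Feighn \cite{BF}. Spines are from \cite{CV,GL}, and we
contract balls with Skora's deformation of trees as developed by
Guirardel-Levitt \cite{GL}. The complexity of a free factor system, and the
device of locating attaching points by projecting ends to minimal subtrees, are
from Handel-Mosher \cite{HM2,HM1}. Our quasi-flat is modeled on the cone of
expansive motions of a convex polygon \cite{CDR,RSS}.

\subsection{Outer space and the Lipschitz metric}

Fix $n\geq2$ and write $F=F_n$. For a nontrivial finitely generated free group
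$A$, an {\it $A$-graph} is a finite connected metric graph $x$ without vertices
of valence one, with an identification of its fundamental group with $A$ up to
conjugacy. Unless $A$ is cyclic, vertices have valence at least three. We write
$T_x$ for the universal cover, $\vol(x)$ for the total length, and $\ell_x(g)$
for the translation length of $g\in A$. Distance in a tree is written $|p-q|$.
For two $A$-graphs put
$$\Lambda(x,y)=\sup_{g\neq1}\frac{\ell_y(g)}{\ell_x(g)}.$$
By a theorem of White (see \cite{FM}), this is the least Lipschitz constant of
an equivariant map $T_x\to T_y$. The supremum is attained on a finite set of
conjugacy classes, the {\it candidates} of $x$, which depends on the marked graph
but not on its edge lengths.

Outer space $\X_n$ consists of the $F$-graphs of volume 1, up to isometries
respecting the markings, and $d=\log\Lambda$. Each such graph has at most $3n-3$
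edges. The metrics on a fixed marked graph $\Gamma$, allowed to vanish on a
forest, form a closed subset $\Sigma_\Gamma$, and these subsets are a locally
finite cover of $\X_n$. The topology is also that of pointwise convergence of
length functions, and the same holds for $F$-graphs of arbitrary volume.

For a nontrivial free factor $A$, let $T_x^A\subseteq T_x$ be the minimal
$A$-invariant subtree and $x|A=T_x^A/A$. Clearly
$\Lambda(x|A,y|A)\leq\Lambda(x,y)$.

\subsection{Two examples}

Both halves of the proof can be seen in $F_2=\langle a,b\rangle$.

\begin{example}\label{barbell}
Let $x(t_1,t_2)$ be the barbell with loops $a,b$ of lengths $e^{-t_1},e^{-t_2}$
and bar of length 1, rescaled to volume 1, where $t_1,t_2\geq0$. Then
$$d(x(t),x(t'))=\max\{0,t_1-t_1',t_2-t_2'\}+O(1).$$
For $\rho$ this is a flat quadrant. The quadrants of the bases $\{a,b\}$,
$\{b,ab\}$ and $\{ab,a\}$ fit together coarsely into a plane. For $d$ the quadrant
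is degenerate, but the segments on which $t_1+t_2$ is constant are not.
\end{example}

\begin{example}\label{twist}
Take the rose with petals $a,b$ of lengths $\eps,1-\eps$, where
$\eps\leq\frac12$. The automorphism $b\mapsto ba^k$ moves it by
$\log(1+|k|\eps)+O(1)$. Hence $m$ bounded moves of this kind add up to a
distance of only $\log m+O(1)$.
\end{example}

\subsection{Asymptotic cones}

Fix a nonprincipal ultrafilter $\omega$, scales $R_\nu\to\infty$ and arbitrary
basepoints in $\X_n$. Let $(\X_\omega,\rho_\omega)$ be the resulting ultralimit
of the spaces $(\X_n,\rho/R_\nu)$. For $\bx=(x_\nu)$ and $\by=(y_\nu)$ put
$d_\omega(\bx,\by)=\lim_\omega d(x_\nu,y_\nu)/R_\nu$. This function is
continuous, and $\rho_\omega$ is its symmetrization. By Example \ref{barbell} it
can vanish on distinct points. Dimension always means covering dimension.

\begin{theorem}\label{dimension}
Let $K\subset\X_\omega$ be compact and finite dimensional.
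\begin{enumerate}[(i)]
\item $\dim K\leq 2n-2$.
\item If $d_\omega(\bx,\by)>0$ for all distinct $\bx,\by\in K$, then
$\dim K\leq 2n-3$.
\end{enumerate}
\end{theorem}

Unlike the Dimension Theorem of \cite{BM}, this assumes that $K$ has finite
dimension, and we do not know whether that hypothesis can be dropped. For the
Main Theorem only cubes are needed.

\subsection{Bounded cancellation}

Let $x,y$ be $A$-graphs and $f:T_x\to T_y$ an equivariant $L$-Lipschitz map. By
the bounded cancellation lemma \cite[Lemma 3.1]{BFH}, $f$ takes each line in
$T_x$ into the $L\vol(x)$-neighborhood of the line in $T_y$ with the same
endpoints in $\partial A$. We need two consequences.

\begin{lemma}\label{twomaps}
If $f,h:T_x\to T_y$ are equivariant and $L$-Lipschitz, then for all $p,q\in T_x$
the distances $|f(p)-f(q)|$ and $|h(p)-h(q)|$ differ by at most $6L\vol(x)$.
\end{lemma}

\begin{proof}
If $A$ is cyclic, both trees are lines, and $f-h$ is a $2L$-Lipschitz function
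of period $\vol(x)$. The claim follows.

Otherwise each vertex $v$ of $T_x$ is the center of an ideal triangle. The points
$f(v)$ and $h(v)$ are within $L\vol(x)$ of all three sides of the corresponding
triangle in $T_y$, hence within $L\vol(x)$ of its center. Every point $p$ is
within $\vol(x)/2$ of a vertex, so $|f(p)-h(p)|\leq3L\vol(x)$.
\end{proof}

Let $B$ be a nontrivial free factor of $A$ and $\xi\in\partial A\setminus\partial
B$. Denote by $\pi_x^B(\xi)$ the point at which rays from $T_x^B$ to $\xi$ leave
$T_x^B$.

\begin{lemma}\label{projection}
If $\Lambda(x,y)\leq L$, there is a $B$-equivariant $L$-Lipschitz map
$f_B:T_x^B\to T_y^B$ such that
$|f_B(\pi_x^B(\xi))-\pi_y^B(\xi)|\leq L\vol(x)$ for all
$\xi\in\partial A\setminus\partial B$.
\end{lemma}

\begin{proof}
Let $f:T_x\to T_y$ be equivariant and $L$-Lipschitz. Let $f_B$ be its restriction
to $T_x^B$ followed by the nearest point projection to $T_y^B$. Put
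$p=\pi_x^B(\xi)$ and $q=\pi_y^B(\xi)$. It suffices to show that
$|f(p)-q|\leq L\vol(x)$. Assume $f(p)\neq q$, and let $U$ be the component of
$T_y\setminus\{q\}$ containing $f(p)$.

If $\xi$ is an end of $U$, then $U$ misses $T_y^B$. Since $p$ lies on a line in
$T_x^B$, the point $f(p)$ is within $L\vol(x)$ of $T_y^B$, and hence of $q$.
Otherwise, choose $\zeta\in\partial B$ which is not an end of $U$. This is
possible because $q$ lies on a line in $T_y^B$. The line from $\xi$ to $\zeta$
passes through $p$ in $T_x$ and misses $U$ in $T_y$, and we reach the same
conclusion.
\end{proof}

\section{Successive minima}

A {\it free factor system} is a possibly empty set $\F=\{[A_1],\dots,[A_k]\}$ of
conjugacy classes of nontrivial subgroups, with representatives such that
$F=A_1*\dots*A_k*F_r$ for some $r\geq0$. A {\it member} of $\F$ is a subgroup in
one of these classes. Members are malnormal, and distinct members intersect
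trivially. An element is {\it carried} by $\F$ if it lies in a member. The
noncontractible components of a subgraph of a marked graph represent a free
factor system. Put
$$\kappa(\F)=\sum_{[A]\in\F}(2\operatorname{rank}A-1).$$

Write $\F\sqsubseteq\F'$ if each member of $\F$ lies in a member of $\F'$. In that
case, by the Kurosh theorem, each member $A$ of $\F'$ splits as
\begin{equation}\label{kurosh}
A=B_1*\dots*B_{k_A}*F_{r_A},
\end{equation}
where the $B_j$ represent the conjugacy classes of members of $\F$ contained in
$A$. Therefore
\begin{equation}\label{kappa}
\kappa(\F')-\kappa(\F)=\sum_{[A]\in\F'}(2r_A+k_A-1).
\end{equation}
A summand is zero if $[A]\in\F$ and positive otherwise. So $\kappa$ is strictly
increasing, from $\kappa(\emptyset)=0$ to $\kappa(\{[F]\})=2n-1$.

\begin{defn}
For $x\in\X_n$, let $\F_x(t)$ be the free factor system represented by the union
of the edges of length at most $t$. The {\it successive minima} and the {\it gaps}
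of $x$ are
\begin{align*}
\mu_j(x)&=\min\{t\mid\kappa(\F_x(t))\geq j\}, && 1\leq j\leq 2n-1,\\
\gamma_j(x)&=\log\mu_{j+1}(x)-\log\mu_j(x), && 1\leq j\leq 2n-2.
\end{align*}
\end{defn}

On $\Sigma_\Gamma$, the function $\mu_j$ is the minimum, over the subgraphs of
$\Gamma$ with $\kappa\geq j$, of the length of the longest edge. So $\mu_j$ is
continuous. The last minimum is the length of the longest edge of $x$, so
$\frac1{3n}\leq\mu_{2n-1}\leq1$.

\begin{lemma}\label{minima}
Let $x,y\in\X_n$ and put $c=2\rho(x,y)+2\log 3n$.
\begin{enumerate}[(i)]
\item $|\gamma_j(x)-\gamma_j(y)|\leq c$.
\item If $\gamma_j(x),\gamma_j(y)>c$, then $\F_x(\mu_j(x))=\F_y(\mu_j(y))$, and
this system has $\kappa=j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=3ne^{\rho(x,y)}$, so that $c=2\log L$. Consider a $\Lambda(x,y)$-Lipschitz
map $x\to y$ compatible with the markings. The edges of length at most $t$ have
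an image of total length less than $Lt$. This image misses an interior point of
each edge of $y$ longer than $Lt$. Hence $\F_x(t)\sqsubseteq\F_y(Lt)$ and
$\mu_j(y)\leq L\mu_j(x)$. By symmetry we get (i).

In (ii), $\kappa(\F_y(t))=j$ for $\mu_j(y)\leq t<\mu_{j+1}(y)$, so $\F_y(t)$ is
constant on this interval. The interval contains $L^2\mu_j(y)$. Thus
$$\F_x(\mu_j(x))\sqsubseteq\F_y(L\mu_j(x))\sqsubseteq\F_y(L^2\mu_j(y))
=\F_y(\mu_j(y)),$$
and the opposite inclusion holds by symmetry.
\end{proof}

\section{Layers and their shapes}\label{layers}

In this section and the next we fix a {\it flag} of distinct free factor systems
$$\emptyset=\F_0\sqsubset\F_1\sqsubset\dots\sqsubset\F_s=\{[F]\}.$$
Note that $s\leq2n-1$. Put $j_i=\kappa(\F_i)$, and for $1\leq i\leq s$ let
$$a_i(x)=\mu_{j_{i-1}+1}(x),\qquad b_i(x)=\mu_{j_i}(x).$$
Also put $b_0=0$. We call $x$ {\it adapted} to the flag if $\F_x(b_i(x))=\F_i$ for
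every $i$. For such $x$ we have $b_{i-1}(x)<a_i(x)\leq b_i(x)$ and
\begin{equation}\label{between}
\F_x(t)=\F_{i-1}\quad\text{for}\quad b_{i-1}(x)\leq t<a_i(x).
\end{equation}
If $[A]\in\F_i$, then $x|A$ is a subgraph of $x$ made of edges of length at most
$b_i(x)$, so
\begin{equation}\label{volume}
\vol(x|A)\leq3n\,b_i(x).
\end{equation}
Distinct members of $\F_i$ have disjoint minimal subtrees in $T_x$.

Choose one subgroup $A$ in each class of $\F_i\setminus\F_{i-1}$ and call it a
{\it new factor of level $i$}. Let $\B_A$ be the set of members of $\F_{i-1}$
contained in $A$.

Suppose first that $A$ is not cyclic. Let $\Pp_A$ be the set of isomorphism
classes of minimal simplicial $A$-trees in which edge stabilizers are trivial,
the nontrivial vertex stabilizers are exactly the groups in $\B_A$, and no vertex
has valence two. It is partially ordered by collapsing orbits of edges. The order
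complex $|\Pp_A|$ is the spine of the Outer space of $A$ relative to $\B_A$. If
$A$ is cyclic then $\B_A=\emptyset$, and we let $\Pp_A$ consist of one tree, the
line with a single orbit of edges.

\begin{lemma}\label{count}
The product of the complexes $|\Pp_A|$, over the new factors of all levels, has
dimension at most $2n-1-s$. If $s=1$ it has dimension at most $2n-3$.
\end{lemma}

\begin{proof}
Let $k=k_A$ and $r=r_A$ be as in (\ref{kurosh}). We claim that
$\dim|\Pp_A|\leq2r+k-2$. This is clear for cyclic $A$. Otherwise, a tree in $\Pp_A$
with $v$ orbits of vertices with trivial stabilizer has $e=v+k+r-1$ orbits of
edges. From $2e\geq3v+k$ we get $v\leq2r+k-2$. A proper collapse decreases $e$,
hence $v$, and this proves the claim.

Every level has a new factor, so by (\ref{kappa}) level $i$ contributes at most
$j_i-j_{i-1}-1$. Summing gives the first assertion. If $s=1$, then $k=0$ and
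$1\leq v\leq2n-2$, which gives the second.
\end{proof}

Let $x$ be adapted and let $A$ be a new factor of level $i$. Collapse each
$T_x^B\subset T_x^A$, $B\in\B_A$, to a point and erase the vertices of valence
two (if $A$ is cyclic, keep one orbit of vertices). The result is a metric tree
$\bar T_x^A$ whose underlying simplicial tree lies in $\Pp_A$. It has at most
$3n-3$ orbits of edges, each of length at most $\vol(x|A)$. For $0<t<a_i(x)$, let
$S_A(x,t)$ be the simplicial tree obtained from $\bar T_x^A$ by collapsing all
edges of length at most $t$.

The preimage in $T_x^A$ of a vertex of $S_A(x,t)$ is a subtree whose edges have
length at most $\max\{t,b_{i-1}(x)\}$. By (\ref{between}) its stabilizer lies in a
member of $\F_{i-1}$. A member of $\F_{i-1}$ that meets $A$ nontrivially belongs
to $\B_A$. It follows that $S_A(x,t)\in\Pp_A$. These trees form a chain as $t$
varies, so we may define the {\it shape} of $x$ at $A$ in barycentric coordinates by
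$$\beta_A(x)=\frac1{a_i(x)}\int_0^{a_i(x)}S_A(x,t)\,dt\ \in\ |\Pp_A|.$$
Thus $\beta_A(x)$ lies in the open star of a vertex $S$ exactly when $S=S_A(x,t)$
for some $t$.

\begin{lemma}\label{continuous}
The map $\beta_A$ takes each compact set of adapted points continuously into a
finite subcomplex of $|\Pp_A|$.
\end{lemma}

\begin{proof}
We may assume that $A$ is not cyclic, and it suffices to consider the adapted
points $x$ of a single $\Sigma_\Gamma$. If there are any, every system in the flag
is represented by a subgraph of $\Gamma$. The construction above, applied to
$\Gamma$, then gives one simplicial tree $\bar T\in\Pp_A$, with edge lengths that
are linear functions of $x$. The tree $\bar T_x^A$ is obtained from $\bar T$ by
collapsing the edges of length zero, which creates no vertices of valence two. So
$S_A(x,t)$ is obtained from $\bar T$ by collapsing the edges of length at most
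$t$. There are finitely many such collapses, and the measure of the set of $t$
giving any one of them depends continuously on the edge lengths and on $a_i(x)$.
\end{proof}

Let $S\in\Pp_A$ and let $g\in A$ be hyperbolic in $S$, with combinatorial
translation length $|g|_S$. Let $\B_S(g)$ be a set of representatives, up to
conjugation by powers of $g$, of the groups in $\B_A$ that fix a vertex on the
axis of $g$. It has at most $|g|_S$ elements. The endpoints $g^\pm\in\partial A$
lie in no $\partial B$ with $B\in\B_A$, so we may put
$$\ell_x^B(g)=|\pi_x^B(g^-)-\pi_x^B(g^+)|.$$
This is the length of the intersection of $T_x^B$ with the axis of $g$ in $T_x$.

\begin{lemma}\label{lengths}
Let $x$ be adapted, let $A$ be a new factor of level $i$, and suppose that
$\beta_A(x)$ lies in the open star of $S$. If $g\in A$ is hyperbolic in $S$, then
$$\frac{a_i(x)}{6n}\,|g|_S\ \leq\ \ell_x(g)-\sum_{B\in\B_S(g)}\ell_x^B(g)\ \leq\
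18n^2\,b_i(x)\,|g|_S.$$
\end{lemma}

\begin{proof}
Write $\bar T=\bar T_x^A$. If the axis of $g$ in $T_x$ meets $T_x^B$, then $B$
fixes a vertex on the axis in $S$. So the middle term is the metric translation
length of $g$ in $\bar T$.

We claim that every $S'=S_A(x,t)$ satisfies
\begin{equation}\label{collapse}
|g|_{S'}\leq|g|_{\bar T}\leq6n|g|_{S'}.
\end{equation}
Let $Y\subset\bar T$ be the preimage of a vertex of $S'$. Its stabilizer is
trivial or belongs to $\B_A$, so it fixes a vertex $v$ of $Y$. A segment in $Y$
starting at $v$ cannot cross two edges in the same orbit, because an element
carrying one to the other would stabilize $Y$ and hence fix $v$. So segments in
$Y$ have at most $6n-6$ edges, which gives (\ref{collapse}).

The upper bound follows from (\ref{collapse}) for $S$ together with
(\ref{volume}). For the lower bound take $t$ close to $a_i(x)$. Then the edges
that survive in $S'$ have length at least $a_i(x)$, and
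$6n|g|_{S'}\geq|g|_{\bar T}\geq|g|_S$.
\end{proof}

\section{Chains with fixed shapes}

We can now prove the general form of Example \ref{twist}. The size $b_1$ of the
bottom layer is allowed to vary freely. This freedom will account for the
difference between the two ranks.

\begin{prop}\label{chains}
Let $E\geq1$ and let $V$ be a set of at most $m$ adapted points such that:
\begin{enumerate}[(a)]
\item any two points of $V$ are joined by a chain in $V$ whose steps have
$\rho\leq\log E$;
\item $b_i(x)\leq E\,a_i(x)$ for all $x\in V$ and all $i$;
\item $b_i(x)\leq E\,b_i(y)$ for all $x,y\in V$ and all $i\geq2$;
\item for each new factor $A$, the set $\beta_A(V)$ lies in the open star of one
vertex $S_A$.
\end{enumerate}
Suppose that $o\in V$ satisfies $b_1(o)\leq E\,b_1(x)$ for all $x\in V$. Then
$$d(x,o)\leq(2n-1)\log(200\,n^3mE^3)\quad\text{for all }x\in V.$$
\end{prop}

\begin{proof}
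Put $L_i=(200n^3mE^3)^i$. We prove by induction on $i$ that
$$\Lambda(x|A,o|A)\leq L_i\quad\text{for all }x\in V\text{ and }[A]\in\F_i.$$
The case $i=s$ gives the proposition, and the case $i=0$ is vacuous. For the
inductive step we may assume that $A$ is a new factor of level $i$. Write $S=S_A$
and $L=L_{i-1}$, and let $1\neq g\in A$. If $g$ is elliptic in $S$, it is carried
by $\F_{i-1}$ and the inductive hypothesis applies. So assume that $g$ is
hyperbolic.

Consider $B\in\B_S(g)$. Such a $B$ can exist only when $i\geq2$. For each $y\in V$
choose a $B$-equivariant $L$-Lipschitz map $h_y:T_y^B\to T_o^B$, with $h_o$ the
identity, and put
$$\delta(y)=|h_y(\pi_y^B(g^-))-h_y(\pi_y^B(g^+))|.$$
Then $\delta(o)=\ell_o^B(g)$ and $\delta(y)\leq L\,\ell_y^B(g)$.

Suppose $y,z\in V$ and $\rho(y,z)\leq\log E$. Apply Lemma \ref{projection} to the
$A$-graphs $y|A$ and $z|A$ to get an $E$-Lipschitz map $f_B:T_y^B\to T_z^B$. The
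number
$$|h_zf_B(\pi_y^B(g^-))-h_zf_B(\pi_y^B(g^+))|$$
differs from $\delta(z)$ by at most $2EL\vol(y|A)$. By Lemma \ref{twomaps}, applied
to the $EL$-Lipschitz maps $h_zf_B$ and $h_y$, it differs from $\delta(y)$ by at
most $6EL\vol(y|B)$. Now fix $x\in V$. By (\ref{volume}) and (c), both volumes are
at most $3nE\,b_i(x)$. Hence
$$|\delta(y)-\delta(z)|\leq24nE^2L\,b_i(x).$$
There is a chain of at most $m$ steps from $x$ to $o$, and summing along it gives
\begin{equation}\label{additive}
\ell_o^B(g)\leq L\,\ell_x^B(g)+24nmE^2L\,b_i(x).
\end{equation}

We have $b_i(o)\leq E\,b_i(x)$, by (c) or by the choice of $o$. Sum
(\ref{additive}) over $\B_S(g)$ and apply Lemma \ref{lengths} at $o$ and at $x$.
This gives
$$\ell_o(g)\leq L\,\ell_x(g)+(24nmE^2L+18n^2E)\,b_i(x)\,|g|_S.$$
By (b) and the lower bound in Lemma \ref{lengths}, we also have
$b_i(x)|g|_S\leq6nE\,\ell_x(g)$. Therefore
$$\frac{\ell_o(g)}{\ell_x(g)}\leq L+144n^2mE^3L+108n^3E^2\leq200n^3mE^3L=L_i,$$
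as required.
\end{proof}

\section{Contracting balls}

To apply the maps $\beta_A$ to a subset of an asymptotic cone we must approximate
it continuously in $\X_n$. This requires a contraction of balls whose size is
controlled uniformly, including in the thin part.

We use the following facts from \cite[\S3]{GL}. A {\it morphism} of trees is an
equivariant surjection such that every segment is a finite union of subsegments
that are mapped isometrically. Let $f:T_0\to T_\infty$ be a morphism of metric
simplicial $F$-trees with finitely many orbits of edges. Skora's construction
gives metric simplicial $F$-trees $T_t(f)$, $t\in[0,\infty]$, running from $T_0$
to $T_\infty$, together with morphisms $T_0\to T_t(f)\to T_\infty$. The tree
$T_t(f)$ depends continuously on $(f,t)$ in the equivariant Gromov-Hausdorff
topology, and hence so do its translation lengths \cite{Pa}.

The topology on morphisms is as follows. Given finitely many points $p$ in the
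source of $f$ and finitely many $g\in F$, a nearby morphism $f'$ must have points
$p'$ in its source such that the distances $|p'-gq'|$ and $|f'(p')-f'(gq')|$ are
close to $|p-gq|$ and $|f(p)-f(gq)|$.

\begin{prop}\label{balls}
Let $Y$ be a compact metric space and $\varphi:Y\to\X_n$ a continuous map into the
closed $\rho$-ball of radius $r$ about $x$. Then $\varphi$ is null-homotopic in the
closed $\rho$-ball of radius $2r+\log2$ about $x$.
\end{prop}

\begin{proof}
We first construct a continuous family of Lipschitz maps $T_x\to T_{\varphi(y)}$.
Consider assignments $y\mapsto\sigma(y)\in T_{\varphi(y)}$. Three distinct points
of $\partial F$ determine one, namely the center of their ideal triangle. Two
assignments $\sigma,\sigma'$ and a continuous function $\lambda:Y\to[0,1]$
determine another, the point $(1-\lambda)\sigma+\lambda\sigma'$ on the segment
between them. Call an assignment a {\it section} if it is obtained from centers by
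finitely many such combinations.

Translates of sections by $F$ are sections, and every point of every
$T_{\varphi(y)}$ is the value of a section. The distance between two sections is
continuous in $y$. Indeed, on each $\Sigma_\Gamma$ the distance between two
centers is the length of a fixed edge path. The general case follows by induction,
since in a tree the distance from $(1-\lambda)p+\lambda p'$ to $q$ is a continuous
function of $\lambda$ and the mutual distances of $p,p',q$.

We want sections $\sigma_v$, indexed equivariantly by the vertices of $T_x$, such
that
\begin{equation}\label{sections}
|\sigma_v(y)-\sigma_w(y)|\leq2e^r|v-w|\quad\text{for every edge }[v,w].
\end{equation}
Near a given $y_0$ we obtain them by extending the vertex images of an
$e^r$-Lipschitz equivariant map $T_x\to T_{\varphi(y_0)}$. So there are families
$\sigma^1,\dots,\sigma^k$ satisfying (\ref{sections}) on open sets $U_1,\dots,U_k$
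that cover $Y$. Choose continuous functions $\lambda_j:Y\to[0,1]$, vanishing
outside $U_j$, such that the sets $\lambda_j^{-1}(1)$ cover $Y$. Put
$\tau^1=\sigma^1$ and $\tau^j=(1-\lambda_j)\tau^{j-1}+\lambda_j\sigma^j$. Distance
in a tree is convex, so $\sigma=\tau^k$ satisfies (\ref{sections}) on all of $Y$.

Give each edge $[v,w]$ of $T_x$ the length $|\sigma_v(y)-\sigma_w(y)|$, collapse
the edges of length zero, and call the result $T_0(y)$. The assignment
$v\mapsto\sigma_v(y)$ extends linearly to a morphism
$f_y:T_0(y)\to T_{\varphi(y)}$. It depends continuously on $y$: follow a point at
a fixed fraction of an edge, and note that its image is a section.

Now deform $T_{\varphi(y)}$ to $T_0(y)$ through the trees $T_t(f_y)$, and then
increase the edge lengths linearly to those of $2e^rT_x$. Every tree in this
homotopy is simplicial, and its length function $\ell$ satisfies
$$e^{-r}\ell_x\leq\ell_{\varphi(y)}\leq\ell\leq2e^r\ell_x.$$
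So its minimal subtree is the universal cover of an $F$-graph, and this graph
varies continuously. Homotopy equivalences between $F$-graphs are surjective, so
its volume lies between $e^{-r}$ and $2e^r$. After rescaling to volume 1, it is
within $\rho$-distance $2r+\log2$ of $x$.
\end{proof}

\begin{cor}\label{extension}
Let $\mathcal N$ be a finite simplicial complex of dimension at most $N$ and let
$r\geq1$. A map from its vertices to $\X_n$ that takes adjacent vertices to points
with $\rho\leq r$ has a continuous extension under which every simplex has
$\rho$-diameter at most $6^Nr$.
\end{cor}

\begin{proof}
Extend over one skeleton at a time. If the $(k-1)$-simplices have diameter at most
$c_{k-1}$, then the boundary of a $k$-simplex is within $c_{k-1}+r$ of one of its
vertices. By Proposition \ref{balls} we may take $c_k=4c_{k-1}+6r$. Since $c_0=0$,
we get $c_k\leq6^kr$.
\end{proof}

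\section{Dimension of asymptotic cones}

We use two standard facts about a compact metric space (see \cite{En}). It has
dimension at most $q$ if and only if it has finite open covers of arbitrarily small
mesh and multiplicity at most $q+1$. If it is a countable union of closed sets of
dimension at most $q$, then it has dimension at most $q$.

\begin{proof}[Proof of Theorem \ref{dimension}]
Let $N=\dim K$.

\smallskip\noindent{\it Step 1: fixing the large gaps.}
By Lemma \ref{minima}(i), the formula
$\gamma_j^\omega(\bx)=\lim_\omega\gamma_j(x_\nu)/R_\nu$ defines a continuous
function $\X_\omega\to[0,\infty]$. By the countable union theorem, we may assume
that there are $\eta>0$ and $I\subseteq\{1,\dots,2n-2\}$ such that on $K$
$$\gamma_j^\omega\geq\eta\ \text{ for }j\in I,\qquad
\gamma_j^\omega=0\ \text{ for }j\notin I,$$
and such that $K$ has diameter at most $\eta/10$.

\smallskip\noindent{\it Step 2: approximating $K$.}
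Let $\eps>0$, and let $M$ be the largest size of a subset of $K$ whose points are
at least $\eps$ apart. Take a finite cover $\{O_v\}$ of $K$ by nonempty open sets,
of mesh less than $\eps$ and multiplicity at most $N+1$. A partition of unity gives
a map $\psi$ from $K$ to the nerve $\mathcal N$ of the cover. Choose points
$\bx_v=(x_{v,\nu})\in O_v$.

There is an index $\nu$ such that, writing $R=R_\nu$ and $x_v=x_{v,\nu}$, we have
$\eps R\geq\log(400n^3M)$ and, for all $v,w$,
$$|d(x_v,x_w)-R\,d_\omega(\bx_v,\bx_w)|\leq\eps R,$$
$$\gamma_j(x_v)\geq(\eta-\eps)R\ \text{ for }j\in I,\qquad
\gamma_j(x_v)\leq\eps R\ \text{ for }j\notin I.$$
Adjacent vertices of $\mathcal N$ have $\rho(x_v,x_w)\leq3\eps R$. Extend
$v\mapsto x_v$ over $\mathcal N$ by Corollary \ref{extension}, and compose with
$\psi$ to obtain a continuous map $\chi:K\to\X_n$.

For each $\bx\in K$ there is a $v$ with $\bx\in O_v$ and
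$\rho(\chi(\bx),x_v)\leq3\cdot6^N\eps R$. By the triangle inequality and Lemma
\ref{minima}(i), there is therefore a constant $C\geq1$, depending only on $N$,
such that for all $\bx,\by\in K$
\begin{gather}
|d(\chi(\bx),\chi(\by))-R\,d_\omega(\bx,\by)|\leq C\eps R,\label{approx}\\
\gamma_j(\chi(\bx))\geq(\eta-C\eps)R\ \text{ for }j\in I,\qquad
\gamma_j(\chi(\bx))\leq C\eps R\ \text{ for }j\notin I.\label{gaps}
\end{gather}

Assume from now on that $C\eps\leq\eta/10$. Any two points of $\chi(K)$ then have
$2\rho+2\log3n\leq0.6\,\eta R$, while their gaps indexed by $I$ are at least
$0.9\,\eta R$. By Lemma \ref{minima}(ii), all points of $\chi(K)$ are adapted to
a single flag, with $\{j_1,\dots,j_s\}=I\cup\{2n-1\}$. Put $E=e^{2nC\eps R}$ and
note that $E\geq3n$. By (\ref{gaps}), we have $b_i\leq Ea_i$ on $\chi(K)$ for
every $i$.

\smallskip\noindent{\it Step 3: a cover of small multiplicity.}
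Let $\Theta$ be the map on $\chi(K)$ whose coordinates are all the shapes
$\beta_A$, together with the functions $\log b_i$ for
$$1\leq i<s\ \text{ in case (i)},\qquad 2\leq i<s\ \text{ in case (ii)}.$$
By Lemmas \ref{count} and \ref{continuous}, $\Theta$ is a continuous map to a
compact polyhedron of dimension at most $q$, where $q=2n-2$ in case (i) and
$q=2n-3$ in case (ii). For case (ii) with $s=1$ this uses the second assertion of
Lemma \ref{count}.

Cover the polyhedron by products of open stars of vertices and open intervals of
length 1. Take a finite open refinement of multiplicity at most $q+1$ and pull it
back to $K$ by $\Theta\chi$. Split each of the resulting sets into classes, putting
two points in the same class if a chain in that set joins them with steps of
$\rho_\omega$-length less than $\eps$. The classes of one set are open and disjoint,
and there are at most $M$ of them. So all the classes together form a finite open
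cover of $K$ of multiplicity at most $q+1$.

\smallskip\noindent{\it Step 4: the mesh is small.}
Let $\bx,\by$ be in the same class, and join them by such a chain with the fewest
points. Nonconsecutive points of the chain are at least $\eps$ apart, so it has at
most $2M$ points. Let $V$ be its image under $\chi$.

The set $V$ satisfies the hypotheses of Proposition \ref{chains} with $m=2M$.
Condition (a) follows from (\ref{approx}), and (b) was noted in Step 2. Conditions
(c) and (d) follow from the choice of the cover and from $\frac1{3n}\leq b_s\leq1$.
So if a point $\mathbf o$ of the chain has $b_1(\chi(\mathbf o))\leq E\min_Vb_1$,
then every point of $V$ has $d$-distance at most $(2n-1)(1+6nC)\eps R$ to
$\chi(\mathbf o)$. By (\ref{approx}),
\begin{equation}\label{small}
d_\omega(\bx,\mathbf o)\leq C'\eps,\qquad d_\omega(\by,\mathbf o)\leq C'\eps,
\end{equation}
where $C'$ depends only on $n$ and $N$.

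In case (i), $b_1$ varies on $V$ by a factor of at most $E$. We may thus take
$\mathbf o=\bx$ and also $\mathbf o=\by$, which gives
$\rho_\omega(\bx,\by)\leq C'\eps$.

In case (ii), take $\mathbf o$ to minimize $b_1\circ\chi$ along the chain. Let
$\theta(t)$ be the maximum of $\rho_\omega$ over the ordered pairs in $K$ with
$d_\omega\leq t$. By compactness and the hypothesis of (ii), $\theta(t)\to0$ as
$t\to0$. From (\ref{small}) we get $\rho_\omega(\bx,\by)\leq2\theta(C'\eps)$.

In both cases the mesh tends to zero with $\eps$. Hence $\dim K\leq q$.
\end{proof}

\begin{remark}\label{thick}
If all the functions $\gamma_j^\omega$ vanish on $K$, then $s=1$, and the proof of
(i) gives $\dim K\leq2n-3$.
\end{remark}

\section{Quasi-flats}

As in Example \ref{barbell}, a maximal flag gives an orthant in $\X_n$, now of
dimension $2n-2$. To assemble orthants into a flat we need a $(2n-3)$-sphere in the
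complex of free factor systems. The topology of this complex is studied in
\cite{BG,Br}, and theta graphs have a distinguished role in \cite{Br}. Our sphere
also comes from a theta graph. It is the boundary of a polytope, a version in
coordinates of the expansion cone of $n+1$ points in convex position \cite{RSS}.
Lemma \ref{cycle} below corresponds to the rigidity of convex cycles and of
crossing bars in \cite{CDR,RSS}. We give a direct proof.

For $y,z\in\R^{\{0,\dots,n\}}$ and $i<j$ put
$$D_{ij}=(j-i)(y_i+y_j)-(z_j-z_i),\qquad s_{ij}=\frac{y_j-y_i}{j-i}.$$
For $i<j<k$ one computes
\begin{equation}\label{slopes}
D_{ik}-D_{ij}-D_{jk}=(j-i)(k-j)(s_{jk}-s_{ij}).
\end{equation}
Let $Z(D)$ be the graph on $\{0,\dots,n\}$ whose edges are the pairs with
$D_{ij}=0$. Call a set of indices {\it straight} if $y$ is affine on it, say
$y_i=\alpha i+\beta$. On such a set $D_{ij}=c_j-c_i$, where
$c_i=\alpha i^2+2\beta i-z_i$. So a straight set that spans a connected subgraph of
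$Z(D)$ spans a complete subgraph.

\begin{lemma}\label{cycle}
If all $D_{ij}\geq0$, then the vertices of any cycle in $Z(D)$ span a complete
subgraph.
\end{lemma}

\begin{proof}
First suppose that two edges $ik,jl$ of $Z(D)$ {\it cross}, meaning that
$i<j<k<l$. By (\ref{slopes}), we have $s_{ij}\geq s_{jk}\geq s_{kl}$ and
$D_{kl}\leq(k-j)(l-k)(s_{jk}-s_{kl})$. Also $s_{ik}\geq s_{jk}$, because $s_{ik}$
is a weighted average of $s_{ij}$ and $s_{jk}$. Applying (\ref{slopes}) to $i,k,l$
gives
$$0\leq D_{il}=D_{kl}-(k-i)(l-k)(s_{ik}-s_{kl})\leq-(j-i)(l-k)(s_{ik}-s_{kl}).$$
Hence $s_{ik}=s_{jk}=s_{kl}$, and $\{i,j,k,l\}$ is straight. Then
$D_{ij}+D_{jk}=D_{ik}=0$, so these four vertices span a connected, and therefore
complete, subgraph.

We now show by induction on its length that a cycle has a straight vertex set.
If it has a chord in $Z(D)$, it splits into two shorter cycles sharing two vertices,
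and we are done. If it has no chord, then by the previous paragraph no two of its
edges cross. So it visits its vertices $i_1<\dots<i_r$ in cyclic order. By
(\ref{slopes}), the slopes $s_{i_pi_{p+1}}$ are nondecreasing, and
$$0=D_{i_1i_r}=\sum_{p=2}^{r-1}(i_p-i_1)(i_{p+1}-i_p)(s_{i_pi_{p+1}}-s_{i_1i_p}).$$
Every term is nonnegative, so all terms vanish and the vertex set is straight.
\end{proof}

The linear map $(y,z)\mapsto D$ vanishes exactly when $y$ is affine and $c$ is
constant. So its image has dimension $(2n+2)-3=2n-1$. The image contains a strictly
positive vector, since $y_i=3i^2$ and $z_i=2i^3$ give $D_{ij}=(j-i)^3$. Hence the
vectors in the image with $D_{ij}\geq0$ and $\sum D_{ij}=1$ form a convex polytope
$\Pi$ of dimension $2n-2$.

To a nonempty proper face of $\Pi$ associate the graph $Z(D)$, for $D$ in its
relative interior. This is an inclusion reversing isomorphism from the poset of
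such faces to a poset $\mathcal Q$ of graphs. Every graph in $\mathcal Q$ has an
edge, and none is complete. Let
$$W=\{w\in[0,\infty)^{\mathcal Q}\mid\text{the support of $w$ is a chain}\}.$$

We claim that $W$, with the metric induced from $\R^{\mathcal Q}$, is bi-Lipschitz
to $\R^{2n-2}$. Identify the affine span of $\Pi$ with $\R^{2n-2}$, placing the
origin in the interior, and let $p_Z$ be the barycenter of the face $Z$. The linear
map $w\mapsto\sum w_Zp_Z$ is a bijection $W\to\R^{2n-2}$. Its inverse is continuous,
and is linear on the cone over each simplex of the barycentric subdivision of
$\partial\Pi$. So the inverse is Lipschitz.

Now identify $F$ with the fundamental group of the graph with two vertices and
edges $e_0,\dots,e_n$ running from the first to the second. Put $g_{ij}=e_i\bar e_j$.
Since $g_{ij}g_{jk}=g_{ik}$, the $n$ elements indexed by the edges of any tree on
$\{0,\dots,n\}$ generate $F$, and so form a basis.

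By Lemma \ref{cycle}, each block of a graph $Z\in\mathcal Q$ is complete. (A block
is a bridge or a maximal 2-connected subgraph.) To a block with vertex set $P$
associate the subgroup $\langle g_{ij}\mid i,j\in P\rangle$. Spanning trees of the
blocks together form a forest, so these subgroups define a free factor system
$\F_Z$. The immersed loop $e_i\bar e_j$ is conjugate into the subgroup of $P$ only
if $i,j\in P$. Thus
\begin{equation}\label{carried}
\F_Z\text{ carries }g_{ij}\quad\Longleftrightarrow\quad ij\text{ is an edge of }Z.
\end{equation}
In particular the systems $\F_Z$ are distinct, nonempty and different from
$\{[F]\}$. Also $Z\subseteq Z'$ implies $\F_Z\sqsubseteq\F_{Z'}$.

For each maximal chain $Z_1\subset\dots\subset Z_{2n-2}$ in $\mathcal Q$, fix a
marked graph with subgraphs $H_1\subset\dots\subset H_{2n-2}$ representing the
systems $\F_{Z_i}$. One can be built from the bottom up using (\ref{kurosh}): join
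the graphs already built for $B_1,\dots,B_{k_A}$ by arcs and attach $r_A$ loops.

Given $w\in W$, choose a maximal chain containing its support and put
$$t_i=w_{Z_i}+\dots+w_{Z_{2n-2}}.$$
Give length $e^{-t_i}$ to the edges of $H_i\setminus H_{i-1}$, where
$H_0=\emptyset$, and length 1 to the edges outside $H_{2n-2}$. The volume lies
between 1 and $3n$. Let $x(w)\in\X_n$ be the rescaled graph.

\begin{prop}\label{flat}
\begin{enumerate}[(i)]
\item The map $w\mapsto x(w)$ is a quasi-isometric embedding $W\to(\X_n,\rho)$.
\item If $w,w'$ are supported on a common maximal chain, with corresponding
coordinates $t_i,t_i'$, then
$$d(x(w),x(w'))=\max\{0,t_1-t_1',\dots,t_{2n-2}-t_{2n-2}'\}+O(1).$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $G$ be the finite set consisting of the $g_{ij}$ and the candidates of all the
marked graphs we have fixed. For $g\in G$ define a linear function
$$u_g(w)=\sum_{Z:\ \F_Z\text{ carries }g}w_Z.$$
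In each of the fixed marked graphs, the immersed loop representing $g$ crosses
boundedly many edges. Before rescaling, the longest of them has length
$e^{-u_g(w)}$. So $\log\ell_{x(w)}(g)=-u_g(w)+O(1)$. Since distances are attained
on candidates,
\begin{equation}\label{formula}
d(x(w),x(w'))=\max_{g\in G}\,(u_g(w)-u_g(w'))+O(1)
\end{equation}
for all $w,w'\in W$. In particular, $\rho(x(w),x(w'))$ equals
$\max_g|u_g(w)-u_g(w')|$ up to a bounded error.

To prove (i) it remains to recover $w$ from the $u_g(w)$ in a Lipschitz way. Write
$u_{ij}=u_{g_{ij}}(w)$. By (\ref{carried}), the nonempty sets
$\{ij\mid u_{ij}\geq\tau\}$ with $\tau>0$ are exactly the edge sets of the graphs in
the support of $w$. A graph $Z$ occurs for an interval of values of $\tau$ of length
$w_Z$. Hence for every $Z\in\mathcal Q$
$$w_Z=\max\Big\{0,\ \min_{ij\in Z}u_{ij}-\max_{ij\notin Z}u_{ij}\Big\},$$
which proves (i).

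On the vectors supported on one maximal chain, each $u_g$ is one of the functions
$t_1,\dots,t_{2n-2},0$, and by (\ref{carried}) all of these occur. So (ii) follows
from (\ref{formula}).
\end{proof}

\section{Applications}

\begin{proof}[Proof of the Main Theorem]
Suppose $f_\nu:[0,R_\nu]^k\to(\X_n,\rho)$ are quasi-isometric embeddings with
uniform constants, where $R_\nu\to\infty$. Form the asymptotic cone with scales
$R_\nu$ and basepoints $f_\nu(0)$. The map $u\mapsto(f_\nu(R_\nu u))$ is a
bi-Lipschitz embedding of $[0,1]^k$ in the cone, so $k\leq2n-2$ by Theorem
\ref{dimension}(i).

If the $f_\nu$ are uniform quasi-isometric embeddings for $d$, then they are so for
$\rho$ as well, and $d_\omega$ is positive on distinct points of the limiting cube.
So $k\leq2n-3$ by Theorem \ref{dimension}(ii).

Proposition \ref{flat}(i) embeds $\R^{2n-2}$ in $(\X_n,\rho)$. For $d$, fix a maximal
chain and consider the $(2n-3)$-simplex
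$$\{t_1\geq\dots\geq t_{2n-2}\geq0,\quad t_1+\dots+t_{2n-2}=c\}.$$
The difference $v$ of two of its points has coordinate sum zero, so
$$\frac{\|v\|_\infty}{2n-3}\leq\max_iv_i\leq\|v\|_\infty.$$
By Proposition \ref{flat}(ii) the simplex embeds quasi-isometrically in $(\X_n,d)$,
with constants independent of $c$. As $c$ grows it contains cubes of every size.
\end{proof}

In the last step the sum $\sum t_i$ plays the role of the potential of \cite{AKB}.
Holding it fixed makes $d$ quasi-symmetric and uses up one dimension. Theorem
\ref{dimension}(ii) shows that this loss cannot be avoided.

\begin{cor}\label{embeddings}
\begin{enumerate}[(i)]
\item If $2\leq m<n$, there is no quasi-isometric embedding
$(\X_n,\rho)\to(\X_m,\rho)$ or $(\X_n,d)\to(\X_m,d)$.
\item Let $Y$ be a symmetric space of noncompact type and rank $k$, or a
Teichm\"uller space of complex dimension $k$ with the Teichm\"uller metric. If $Y$
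embeds quasi-isometrically in $(\X_n,\rho)$ then $k\leq2n-2$, and if it embeds in
$(\X_n,d)$ then $k\leq2n-3$. If $(\X_n,\rho)$ embeds quasi-isometrically in $Y$
then $k\geq2n-2$.
\end{enumerate}
\end{cor}

\begin{proof}
Geometric rank is monotone under quasi-isometric embeddings, and the geometric rank
of $Y$ is $k$ by \cite{Kl} and \cite{EMR} respectively.
\end{proof}

\begin{cor}\label{deep}
For every $L$ there is $c=c(n,L)>0$ with the following property. If $R\geq1/c$ and
$f:[0,R]^{2n-2}\to(\X_n,\rho)$ is an $(L,L)$-quasi-isometric embedding, then some
graph in the image of $f$ has an embedded loop shorter than $e^{-cR}$.
\end{cor}

\begin{proof}
Otherwise there are counterexamples $f_\nu$ for $c=1/\nu$, defined on cubes of side
$R_\nu\geq\nu$. Every graph $x$ has an embedded loop of length at most $3n\mu_1(x)$,
and $\mu_{2n-1}(x)\leq1$. So all gaps on the image of $f_\nu$ are at most
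$R_\nu/\nu+\log3n$. In the limit we obtain a cube of dimension $2n-2$ in an
asymptotic cone on which every $\gamma_j^\omega$ vanishes. This contradicts Remark
\ref{thick}.
\end{proof}

\end{document}
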